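\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\cS}{\mathcal S}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\G}{\mathsf G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ple}{\preccurlyeq}
\newcommand{\pge}{\succcurlyeq}

\title{Point-transitive generalised hexagons of order $(s,s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bamberg, Glasby, Popiel, Praeger and Schneider proved that a group acting primitively on the points of a finite thick generalised hexagon is almost simple of Lie type. We determine the hexagon itself when its two parameters are equal and large, assuming only transitivity on points. With at most finitely many exceptions, a point-transitive generalised hexagon of order $(s,s)$ is the split Cayley hexagon or its dual, and the group contains $\G_2(s)$. This also determines the vertex-transitive Moore graphs of girth $12$ and large valency.
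\end{abstract}

\maketitle

\section{Introduction}

The known finite thick generalised hexagons all come from Tits's geometries for groups of Lie type~\cite{Tits}. Up to duality, they are the split Cayley hexagons $\mathsf H(q)$, belonging to $\G_2(q)$, and the twisted triality hexagons, belonging to ${}^3\mathsf D_4(q)$. It is an old problem to decide how little symmetry forces a hexagon to be one of these. Buekenhout and Van Maldeghem~\cite{BVM94} showed that distance-transitivity is enough. Under the much weaker assumption of transitivity on points, they showed that the almost simple groups in the Atlas give nothing new~\cite{BVM93}.

Recall that the incidence graph of a \emph{generalised hexagon} has diameter $6$ and girth $12$. The hexagon has \emph{order} $(s,t)$ if lines have $s+1$ points and points lie on $t+1$ lines, and is then \emph{thick} if $s,t\ge2$. The order of $\mathsf H(q)$ is $(q,q)$. For projective planes, it is conjectured that point-transitivity characterises the Desarguesian examples; see Gill~\cite{Gill}. For quadrangles, Burness, Feng and Lu~\cite{BFL} recently classified the flag-transitive examples that are primitive on both points and lines. For hexagons and octagons, work of Schneider and Van Maldeghem~\cite{SVM} led to the following reduction.

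\begin{theorem}[Bamberg et al.~{\cite[Theorem 1.2]{BGPPS}}]
A point-primitive group of collineations of a finite thick generalised hexagon or octagon is almost simple of Lie type.
\end{theorem}

Morgan and Popiel~\cite{MP} then treated the Suzuki and Ree groups, and Glasby, Pierro and Praeger~\cite{GPP} excluded the actions of $\PSL_n(q)$ on subspaces. We treat all groups at once for hexagons with equal parameters, and we do not assume primitivity.

\begin{theorem}\label{main}
There is a constant $s_0$ with the following property. Let $\cS$ be a finite generalised hexagon of order $(s,s)$ with $s>s_0$, and let $G\le\operatorname{Aut}(\cS)$ be transitive on points. Then $s$ is a prime power, $\cS$ is $\mathsf H(s)$ or its dual, and $G$ has socle $\G_2(s)$.
\end{theorem}

In particular, $G$ is then flag-transitive and primitive on both points and lines. We have not computed $s_0$, and we prove nothing for $s\ne t$.

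The proof begins with the trace method of Higman and Benson~\cite{Benson}, which was developed for hexagons in~\cite{TTV,PTV}. Combining it with the Brauer construction from modular representation theory gives exact character values. These yield an analogue of Baer's theorem on involutions of planes~\cite{Baer}, together with strong bounds for collineations of odd prime order. We reduce to groups of Lie type using the Classification of Finite Simple Groups. We then study the fixed structure of a long root subgroup, comparing its size with the orbit lengths of a Heisenberg group. Lists of maximal subgroups are needed only for three families of small rank.

A \emph{Moore graph} of girth $12$ and valency $s+1$ is a regular graph with these parameters and $2(s+1)(s^4+s^2+1)$ vertices, the least conceivable number.

\begin{corollary}\label{cor}
For $s>s_0$, a Moore graph of girth $12$ and valency $s+1$ is vertex-transitive if and only if $s$ is a power of $3$ and the graph is the incidence graph of $\mathsf H(s)$.
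\end{corollary}

\section{Background}

Let $\cS$ be a generalised hexagon of order $(s,s)$ with $s\ge3$. We identify $\cS$ with its incidence graph, so \emph{vertices} are points or lines, and edges are flags. Put
\[
\Phi_\pm=s^2\pm s+1,\qquad \Phi=\Phi_+\Phi_-,\qquad v=(s+1)\Phi .
\]
There are $v$ points and $v$ lines. The numbers $\Phi_\pm$ are odd and coprime, $9\nmid\Phi$, $\gcd(\Phi_+,s+1)=1$, and $\gcd(\Phi_-,s+1)$ divides $3$. If a group is transitive on points, then counting flags shows that each of its orbits on vertices has length divisible by $\Phi$. We write $m_p$ for the $p$-part of $m$, and $A\lesssim B$ if $A/B$ is bounded above.

\subsection{Fixed structures}

A \emph{weak subhexagon} is a subgraph of diameter $6$ and girth $12$. By \cite[Theorem 1.6.2]{VM}, it either has an order $(a,b)$ with $a,b\ge1$, or is a \emph{grid}. A grid consists of $i+1$ points and $j+1$ lines ($i,j\ge1$), with a path of length $3$ from each of these points to each of these lines. If $i=j=s$, we call the grid \emph{full} and these $s+1$ points its \emph{poles}. A weak subhexagon with two adjacent vertices of valency at least $3$ is thick.

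For a subhexagon of order $(a,b)$, write $n=ab$ and $\mu=\min(a,b)$. It has $(a+1)(n^2+n+1)$ points and $(b+1)(n^2+n+1)$ lines, and the following hold.
\begin{itemize}
\item[(S1)] If it is thick, then $n$ is a square and $\mu\ge n^{1/4}$ \cite{FH,HR}. So it has $\lesssim n^{11/4}$ vertices.
\item[(S2)] If it has a proper subhexagon of order $(a',b')$, then $(a'b')^2\le n$ \cite{Thas}.
\end{itemize}
Thus a proper subhexagon of $\cS$ has $n\le s$, and if it is thick then $a,b<s$.

For a collineation or group of collineations $X$, let $F(X)$ be the subgraph of fixed vertices. Let $\pi(X)$, $\lambda(X)$ and $\varphi(X)$ be its numbers of points, lines and flags. By \cite[Theorem 4.4.2]{VM}, $F(X)$ is a possibly empty set of pairwise opposite vertices, a tree of diameter at most $6$, or a weak subhexagon. Hence it has $\lesssim s^3$ vertices if $X\ne1$. If $X$ is a $p$-group, then all valencies in $F(X)$ are congruent to $s+1$ modulo $p$.

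The \emph{centre} of a tree $F(X)$ is its central vertex, or the point of its central edge. It is fixed by the normaliser of $X$ and lies within distance $3$ of every vertex of $F(X)$.

The first lemma is a variant of \cite[Lemma 2.1]{BGPPS} and \cite[Lemma 3.2]{SVM}.

\begin{lemma}\label{comm}
Let $g$ and $h$ be commuting collineations fixing vertices $w$ and $w'$ respectively.
\begin{enumerate}[{\rm(i)}]
\item If $w$ and $w'$ are adjacent, then $g$ fixes $w'$ or $h$ fixes $w$.
\item If $w\ne w'$ have a common neighbour $m$, then $g$ or $h$ fixes $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise $w,w',wh,w'g$ or $w,m,w',mh,wh,mgh,w'g,mg$ is a closed non-backtracking walk of length less than $12$.
\end{proof}

\begin{lemma}\label{abelian}
An abelian group of collineations of $\cS$ has order $\lesssim s^{17}$. If it fixes a thick subhexagon pointwise, then its order is at most $s^3$.
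\end{lemma}

\begin{proof}
We show by induction that, in a thick hexagon of order $(a,b)$, an abelian group $X$ fixing a thick subhexagon pointwise has order at most $n^{3/2}$. Choose $1\ne g\in X$ with $F(g)$ maximal. The kernel of $X$ on $F(g)$ is semiregular on the vertices outside $F(g)$. So its order is at most $\max(a,b)\le n^{3/4}$. The quotient has order at most $n^{3/4}$, by (S2) and induction.

In general, fix an ordinary hexagon pointwise, together with one further neighbour of each of two adjacent vertices in it. This gives a subgroup of index $\lesssim s^{14}$ fixing a thick subhexagon.
\end{proof}

\subsection{Traces}

For any geometry with point--line incidence matrix $I$, put $A=II^{\mathsf T}$. For a hexagon of order $(a,b)$, the matrix $A$ has a simple eigenvalue $(a+1)(b+1)$ and eigenvalues $a+b\pm\sqrt n$ of multiplicities
\[
m_\pm=\frac{n(a+1)(b+1)(n\pm\sqrt n+1)}{2(a+b\pm\sqrt n)} .
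\]
Its remaining eigenvalue is $0$, of multiplicity $a^3\theta$, where $\theta=(n^2+n+1)/(a^2+ab+b^2)$; see \cite[\S6.5]{BCN}. Direct calculation gives
\begin{gather}
(a^3+b^3)\theta-m_+-m_-=\theta(a-b)^2(a+b)-n-n^2,\label{id1}\\
|m_+-m_-|=\frac{n^{3/2}(a^2-1)(b^2-1)}{a^2+ab+b^2}\le\tfrac12(a^3+b^3)\theta.\label{id2}
\end{gather}

For $\cS$ itself the eigenvalues are $(s+1)^2$, $3s$, $s$ and $0$. Let $\alpha$ and $\beta$ be the characters of $\operatorname{Aut}(\cS)$ on the eigenspaces for $3s$ and $s$, and put $\chi=1-\pi-\lambda+\varphi$. If $F(g)$ is a subhexagon of order $(a,b)$, then
\[
\chi(g)=n^3,\qquad \pi(g)+\lambda(g)-2=(a^3+b^3)\theta+2(m_++m_-).
\]

Let $N_j(g)$ count the non-backtracking paths $x_0,L_0,\dots,x_j,L_j$ with $(x_j,L_j)=(x_0,L_0)g$. If $j|g|<6$, then $N_j(g)=0$, because the translates of such a path would form a closed non-backtracking walk of length less than $12$. We claim that
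\begin{align}
N_1&=s^2+\chi+s(2-\pi-\lambda+3\alpha+\beta),\label{N1}\\
N_2&=s^4+\chi+s^2(\pi+\lambda-2-3\alpha-3\beta),\label{N2}
\end{align}
and hence that
\begin{equation}\label{N12}
N_2+sN_1=(s+1)(s^3+\chi)-2s^2\beta .
\end{equation}
To see this, let $P$ and $\Lambda$ be the operators on functions of flags that sum over the flags with the same point and with the same line. Then $N_j(g)=\tr(gS^j)$, where $S=(\Lambda-1)(P-1)$. The operator $S$ acts as $s^2$ on constants. It acts as $-s$ on the lifts of $\ker I^{\mathsf T}$ and $\ker I$, whose characters are $\pi-1-\alpha-\beta$ and $\lambda-1-\alpha-\beta$. Each eigenvector of $A$ with eigenvalue $\xi\in\{3s,s\}$ generates a $2$-dimensional space on which $S$ has trace $\xi-2s$ and determinant $s^2$. Finally, $S$ acts as $1$ on $\ker P\cap\ker\Lambda$, whose character is $\chi$. Adding these contributions gives \eqref{N1} and \eqref{N2}.

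\begin{lemma}\label{brauer}
Let $g$ have prime order $p$, and let $A_g$ be the matrix $A$ of the geometry $F(g)$, reduced modulo $p$. Let $\mathcal E$ be a set of eigenvalues of $A$, none congruent modulo $p$ to an eigenvalue outside $\mathcal E$. Then the trace of $g$ on the sum of the eigenspaces for $\mathcal E$ equals the number of eigenvalues of $A_g$, with algebraic multiplicity, that lie in $\mathcal E$ modulo $p$.
\end{lemma}

\begin{proof}
The projection $e$ onto this sum is a polynomial in $A$ over the $p$-adic integers. Its image is a direct summand of a permutation module for $\langle g\rangle$, so it is a sum of trivial and regular modules. The required trace is the number of trivial summands.

Restricting rows and columns to the fixed points and reducing modulo $p$ is a ring homomorphism on the matrices commuting with $g$. This is the Brauer construction, and the number of trivial summands is the rank of the image of $e$ \cite{Broue}. The homomorphism sends $A$ to $A_g$. So it sends $e$ to the projection onto the relevant generalised eigenspaces of $A_g$.
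\end{proof}

\subsection{Collineations of prime order}

\begin{lemma}\label{inv}
Every involution $z$ fixes a flag. If $s$ is even, then $F(z)$ is a tree or a thick subhexagon. If $s$ is odd, then $F(z)$ is a full grid or a subhexagon of order $(\sqrt s,\sqrt s)$.
\end{lemma}

\begin{proof}
If $s$ is even, then the number of flags is odd, as are all valencies in $F(z)$. So let $s$ be odd. By Lemma~\ref{brauer}, $\gamma=\alpha(z)+\beta(z)$ is the number of nonzero eigenvalues of $A_z$. Also $N_2(z)=0$.

If $z$ fixed no flag, then $\gamma=0$, and \eqref{N2} would give $(s^2-1)(s^2-1+\pi+\lambda)=0$. So $F(z)$ contains a flag. Its valencies are even, so it is a weak subhexagon.

Suppose that it is a grid, so that $i$ and $j$ are odd, and put $K=(i+1)(j+1)$. Then $\pi=K+i+1$, $\lambda=K+j+1$ and $\chi=ij$. The matrix $A$ of the grid has eigenvalues $1$, $i+2$, $j+2$, $0$, with multiplicities $ij$, $j$, $i$, $i$, together with the roots of $x^2-(i+j+3)x+K$. Hence $\gamma=K$, and \eqref{N2} becomes
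\[
(s^2+i)(s^2+j)=s^2(i+1)(j+1).
\]
Since $s^2+i-s(i+1)=(s-1)(s-i)\ge0$, and similarly for $j$, we get $i=j=s$.

If $F(z)$ has order $(a,b)$, then $a$ and $b$ are odd, so $\gamma=m_++m_-$. By \eqref{id1} and \eqref{N2},
\[
(s^2-n)(s^2-n^2)+s^2\theta(a-b)^2(a+b)=0.
\]
As $n\le s$, both terms are nonnegative. So $a=b$ and $n=s$.
\end{proof}

\begin{lemma}\label{free}
Let $G$ be transitive on points, and let $g\in G$ have prime order $p$ and fix no flag. Then $p$ is odd and divides $v$, and the following hold.
\begin{enumerate}[{\rm(i)}]
\item If $p\ge5$ and $p\mid\Phi_\pm$, then $(s+1)\Phi_\mp$ divides $|g^G|$.
\item If $p\ge5$ and $p\mid s+1$, then $\Phi$ divides $3|g^G|$.
\item If $p=3$, then $\Phi_+$ divides $|g^G|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The prime $p$ divides the number $(s+1)v$ of flags, and is odd by Lemma~\ref{inv}. Note that $A_g=0$. By double counting, $|g^G|\tr(gA)$ and $|g^G|N_j(g)$ are multiples of $v$, while $|g^G|\pi(g)$ and $|g^G|\lambda(g)$ are multiples of $\Phi$.

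Let $p\ge5$. By Lemma~\ref{brauer}, $(\alpha(g),\beta(g))$ is $(0,-1)$, $(-1,0)$ or $(0,0)$ according as $p$ divides $\Phi_+$, $\Phi_-$ or $s+1$. So $\tr(gA)=(s+1)^2+3s\alpha+s\beta$ equals $\Phi_+$, $\Phi_-$ or $(s+1)^2$ respectively. This gives (i) and (ii).

If $p=3$, then $N_1(g)=0$, so $s\mid\chi(g)$ by \eqref{N1}. Hence $g$ fixes a vertex, and so $3\mid s+1$. Now $\beta(g)=0$, and \eqref{N12} gives $N_2(g)=(s+1)(s^3+1-\pi-\lambda)$. Therefore $\Phi$ divides $(s^3+1)|g^G|$, which gives (iii).
\end{proof}

\begin{lemma}\label{fixer}
Let $g$ have prime order $p$, and suppose that $F(g)$ is thick of order $(a,b)$.
\begin{enumerate}[{\rm(i)}]
\item If $p\ge5$ and $p\nmid s$, then $(a+b)n^2\lesssim s$.
\item If $p=3$ and $s\equiv2\pmod3$, then $\mu n^2\lesssim s^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $a\equiv b\equiv s\pmod p$. So the numbers $a+b\pm\sqrt n$ are congruent to $3s$ and $s$ in some order.

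In (i), Lemma~\ref{brauer} gives $\{\alpha(g),\beta(g)\}=\{m_+,m_-\}$. By \eqref{N1} and \eqref{id2},
\[
0\le N_1(g)\le s^2+n^3-\tfrac12s(a^3+b^3)\theta .
\]
Since $n\le s$ and $(a^3+b^3)\theta\ge(a+b)n^2/3$, we obtain $(a+b)n^2\le6(s+n^2)$. This gives the result if $a+b\ge12$, and otherwise the result is trivial.

In (ii), Lemma~\ref{brauer} gives $\beta(g)\in\{m_+,m_-\}$, so $\beta(g)\gtrsim\mu n^2$. The left side of \eqref{N12} is nonnegative and $\chi(g)=n^3\le s^3$. Hence $\beta(g)\lesssim s^2$.
\end{proof}

\section{The proof}

To prove Theorem~\ref{main}, it suffices to establish its conclusion for some term of any sequence of the following kind.

\begin{hypothesis}\label{hyp}
The pair $(\cS,G)$ runs through a sequence in which $\cS$ is a generalised hexagon of order $(s,s)$, the group $G\le\operatorname{Aut}(\cS)$ is transitive on points, and $s\to\infty$.
\end{hypothesis}

We pass to subsequences freely, so that all terms fall under the same alternative in each division into cases. Assertions refer to all sufficiently large terms.

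\subsection{Reduction to groups of Lie type}

\begin{lemma}
The group $G$ has no nontrivial abelian normal subgroup.
\end{lemma}

\begin{proof}
Let $N\ne1$ be an elementary abelian normal $p$-subgroup. All point stabilisers in $N$ have the same order. If $N_x$ moved a line $L$ through a point $x$, then Lemma~\ref{comm} would give $N_{x'}\le N_L\le N_x$ for the other points $x'$ of $L$. Then $N_x=N_{x'}$ would fix $L$. So $N_x$ fixes every line through $x$.

By Lemma~\ref{comm}(ii), $N_L\not\le N_x$ for at most one line $L$ through $x$. For the other $s$ lines we have $N_{x'}\le N_L=N_x$ for all points $x'$ of $L$, so $N_x$ fixes these lines pointwise. The same holds at every point of $F(N_x)$. Thus $F(N_x)$ is a weak subhexagon with adjacent vertices of valency $s+1$, and so $N_x=1$.

Hence $|N|\le v_p$, and Lemma~\ref{free} applies to each $1\ne g\in N$. In its three cases, $|N|$ is at most $\Phi_\pm$, $s+1$ and $3(s+1)$ respectively. In each case $|g^G|>|N|$, which is absurd.
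\end{proof}

\begin{lemma}\label{lie}
The group $G$ is almost simple, and its socle $T$ is of Lie type and of bounded rank.
\end{lemma}

\begin{proof}
The socle is a product of nonabelian simple factors. Suppose that there are $m\ge2$ of them.

Suppose first that an involution in one factor fixes a tree. The other factors fix its centre $w$. So every vertex of $w^G$ is fixed by all factors but at most one. Some factor then fixes at least $\Phi/2$ vertices, contrary to the bound $\lesssim s^3$.

By Lemma~\ref{inv} and (S1), each involution in a factor therefore fixes a point at which it fixes only $\lesssim s^{3/4}$ lines. Say that this point \emph{belongs} to the factor. We can split the factors into two families so that the set $X_i$ of points belonging to a member of the $i$th family has size at least $v/3$. If $G$ is intransitive on the factors, take unions of orbits. Otherwise take families of size at least $m/3$, and share each point equally among the factors to which it belongs; every factor receives weight $v/m$.

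The collinearity graph has valency $s(s+1)$, and its other eigenvalues have absolute value less than $2s$. By the expander mixing lemma, $X_1\times X_2$ contains $\gtrsim s^2v$ collinear pairs. For $x\in X_i$, choose an involution witnessing this membership. By Lemma~\ref{comm}(ii), the line joining a collinear pair is fixed by one of the two chosen involutions. So there are $\lesssim s^{7/4}v$ such pairs, a contradiction. Thus $m=1$.

Since $|G|\ge v$, we have $|T|\to\infty$. Any involution $z\in T$ fixes a point, so $v\le|z^G|\pi(z)$ and $s^2\lesssim|z^G|$. The group $A_d$ has an involution with at most $d^4$ conjugates and an abelian subgroup of order $3^{\lfloor d/3\rfloor}$. A classical group of dimension $d$ over $\mathbb F_q$ has an involution with $q^{O(d)}$ conjugates and an abelian subgroup of order at least $q^{cd^2}$, where $c>0$ is absolute. In both cases Lemma~\ref{abelian} bounds $d$. The Classification of Finite Simple Groups completes the proof.
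\end{proof}

\subsection{Root subgroups}

We may assume that the Lie type of $T$ is fixed. Let $q\to\infty$ be its field parameter, $r$ the characteristic, and $U$ a Sylow $r$-subgroup of $T$. By Lemma~\ref{abelian} and the inequality $v\le|G|$, each of $q$ and $s$ is at most a fixed power of the other. Write $A\ple B$ if $A\le Bq^{o(1)}$, and $A\approx B$ if $A\ple B\ple A$. Then $|G:T|\approx1$, so every $T$-orbit on vertices has length $\pge s^4$.

We use the following standard facts; see \cite[\S4]{CKS} and \cite{GLS}. Let $Z\le Z(U)$ be a long root subgroup of order $q$. In the Suzuki and Ree groups we take $Z=Z(U)$, and we regard symplectic groups in characteristic $2$ as being of type $\mathsf B$. The normaliser $N_T(Z)$ is parabolic, and induces on $Z$ an irreducible group of order less than $q$. If $R$ is its unipotent radical, then $Z$ has $\approx|R|$ conjugates in $G$. So $|g^G|\ple q|R|$ for $g\in Z$.

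Call $T$ \emph{generic} if it is not a Suzuki or Ree group, $\G_2(3^f)$, $\mathsf B_\ell(2^f)$ with $\ell\ge2$, or $\mathsf F_4(2^f)$. If $T$ is generic, then $|R|=q^{2k+1}$, and commutation defines a nondegenerate alternating $\mathbb F_q$-form on $R/Z$ with values in $Z$. Here $k=0$ only for $\PSL_2(q)$.

\begin{lemma}\label{heis}
If $T$ is generic and $Y\le R$ does not contain $Z$, then $|Y|\le q^k|Y\cap Z|$.
\end{lemma}

\begin{proof}
Choose a subgroup $Z_0\ge Y\cap Z$ of index $r$ in $Z$. The form reduces modulo $Z_0$ to a nondegenerate $\mathbb F_r$-form, for which $YZ/Z$ is totally isotropic.
\end{proof}

We also use the following consequence of transitivity. If $X\le G$ fixes a point, then
\begin{equation}\label{count}
v\le|G:N_G(X)|\,\pi(X).
\end{equation}
The right side may be divided by the number of conjugates of $X$ that fix a given point. The same holds for conjugacy classes of elements.

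\subsection{A Sylow subgroup fixing a point}

\begin{lemma}\label{parabolic}
If $r\nmid s+1$ and $U$ fixes a point, then the conclusion of Theorem~\ref{main} holds.
\end{lemma}

\begin{proof}
The group $U$ fixes a flag. Every point stabiliser in $T$ contains a Sylow $r$-subgroup, and so lies between $O^{r'}(P)$ and $P$ for some proper parabolic subgroup $P$ (Tits's lemma; see~\cite{Seitz}). As $P\cap N_T(Z)$ contains a Cartan subgroup, which is irreducible on $Z$, all nontrivial elements of $Z$ fix the same points. If $T$ has $BN$-rank one, the same is true of all nontrivial elements of $U$.

\emph{Step 1: $F(Z)$ is a tree.} Otherwise it is a weak subhexagon. It is then determined by its points, so it equals $F(g)$ for all $1\ne g\in Z$. Some vertex of a flag fixed by $U$ has a neighbour $w'\notin F(Z)$. Then $|U:U_{w'}|\le s$ and $U_{w'}\cap Z=1$.

If $T$ has rank one, then $U_{w'}=1$, so $|R|\le s$. If $T$ is generic, then $q^{k+1}\le s$ by Lemma~\ref{heis}, so $|R|\le s^2/q$. Both contradict \eqref{count}, which gives $s^5\ple|R|s^3$.

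In the remaining cases we obtain $s\ge q^e$ and $v/\pi(Z)\ple q^d$, as follows.
\[
\begin{array}{c|cccc}
T&\G_2(3^f)&\mathsf B_\ell(2^f)&\mathsf F_4(2^f)&{}^2\mathsf F_4(q)\\\hline
e&2&2\ell-3&5&5\\
d&3&2\ell-2&8&10
\end{array}
\]
For the first three groups, $e$ comes from Lemma~\ref{heis} applied to the long root subsystem subgroup of type $\mathsf A_2$, $\mathsf D_\ell$ or $\mathsf D_4$. The value of $d$ comes from \eqref{count}: of the $\approx q^5$, $q^{4\ell-5}$, $q^{15}$ conjugates of $Z$, the numbers lying in $U$ are $\pge q^2$, $q^{2\ell-3}$, $q^7$ respectively.

For ${}^2\mathsf F_4(q)$ we have $|R|=q^{10}$, and commutation gives a nondegenerate pairing into $Z$ between the groups $R/C_R(Z_2(R))$ and $Z_2(R)/Z$, both of order $q^4$ \cite{Tits83}. The sections given by $R_{w'}$ are orthogonal, so $|R:R_{w'}|\ge q^5$.

Now $v/\pi(Z)\gtrsim s^2$ always. If $r=2$, then $s$ is even and $F(Z)$ is thick, so $v/\pi(Z)\gtrsim s^{9/4}$. Every column of the table gives a contradiction.

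\emph{Step 2: identification.} For each $T$-conjugate $Z'$ of $Z$, let $c(Z')$ be the centre of the tree $F(Z')$. These vertices form a $T$-orbit $\mathcal O$, of length $\pge s^4$. If $Z'$ and $Z''$ commute, then $c(Z')\in F(Z'')$. So $c(Z')$ and $c(Z'')$ are equal or at distance $2$.

The map $c$ is injective. Indeed, $N_T(Z)$ is maximal unless $T=\PSL_m(q)$ with $m\ge3$. In that case a larger stabiliser would make $T$ doubly transitive on $\mathcal O$. The vertices of $\mathcal O$ would then be pairwise at distance $2$, giving $|\mathcal O|\le s+1$.

If $T$ has rank one, then $|U|+1=|\mathcal O|\pge s^4$. But $U$ is semiregular on the points outside $F(U)$, one of which is collinear with a point of $F(U)$. So $|U|\le s(s+1)$, a contradiction. If $T=\PSL_3(q)$, then $q^3\pge s^4$. But $T$ has $q+1$ pairwise commuting root subgroups, so $q\le s$, again a contradiction.

Every other group except $\G_2(q)$ and ${}^3\mathsf D_4(q)$ has two commuting subgroups $\langle Z_1,Z_3\rangle$ and $\langle Z_2,Z_4\rangle$, each generated by two opposite conjugates of $Z$. They are isomorphic to $\SL_2(q)$, or to ${}^2\mathsf B_2(q)$ if $T={}^2\mathsf F_4(q)$. As $\cS$ has no quadrangles, the four vertices $c(Z_i)$ have a common neighbour. Hence opposite root subgroups have centres at distance $2$. But $\approx|\mathcal O|$ root subgroups are opposite to $Z$, and only $s(s+1)$ vertices are at distance $2$ from $c(Z)$.

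So $T$ is $\G_2(q)$ or ${}^3\mathsf D_4(q)$. The conjugates of $Z$ and their maximal commuting sets form the classical hexagon $\Delta$ of $T$. The centres of the members of such a set have a common neighbour. This extends $c$ to the lines of $\Delta$, and injectively, because their stabilisers are maximal in $T$. The image is a subhexagon with $\pge s^4$ vertices, so it is $\cS$. Since $\cS$ has equal parameters, $T=\G_2(q)$ and $q=s$.
\end{proof}

\subsection{Characteristic $2$}

We first record an arithmetic observation.

\begin{lemma}\label{arith}
It is impossible that $\Phi\mid3(q^2-1)$ and $q\le m^2$, where $m=(s^2-1)_r$.
\end{lemma}

\begin{proof}
Since $m\le2(s+1)$, the integer $j=3(q^2-1)/\Phi$ is bounded. As $\Phi\equiv3\pmod m$, the number $3j+3$ is divisible by $\min(m,q^2)\ge\sqrt q$, which is absurd.
\end{proof}

\begin{lemma}\label{two}
If $r=2$, then $s$ is even.
\end{lemma}

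\begin{proof}
Let $s$ be odd. We first show that, in any hexagon of odd order $(s,s)$, a $2$-group $X$ of collineations has order $\lesssim s^2$.

The group $X$ has an orbit on flags $(x,L)$ of length at most $(s+1)_2^2$. The stabiliser of such a flag fixes a second point of $L$ and a second line through $x$. A subgroup of index at most $(s-1)_2^2$ in it fixes a third of each. So some subgroup $K$ of index at most $(s^2-1)_2^2$ in $X$ fixes a thick subhexagon pointwise. We are done if $K=1$.

Otherwise let $z$ be a central involution of $K$. By Lemma~\ref{inv}, $F(z)$ has order $(\sqrt s,\sqrt s)$, and by (S2) it is a maximal proper subhexagon. So a $2$-group fixing it pointwise is semiregular on $s-\sqrt s$ points, and has order at most $(s-\sqrt s)_2\le\sqrt s$. Induction gives $|K|\le s$. Since $s$ is an odd square, $(s^2-1)_2\lesssim\sqrt s$. Hence $|X|\lesssim s^2$ again.

Now let $1\ne g\in Z$. Suppose that $F(g)$ is a full grid. Counting poles shows that $\Phi$ divides $|g^G|$. Thus $|U|^2\lesssim s^4\ple q|U|$, which forces $T=\PSL_2(q)$. All involutions of $U$ are then conjugate, so $K=1$ when we take $X=U$. This contradicts Lemma~\ref{arith}.

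So $F(g)$ has order $(\sqrt s,\sqrt s)$. The group $U$ acts on it with kernel of order at most $\sqrt s$ and image of order $\lesssim s$. Hence $|U|\lesssim s^{3/2}$. By \eqref{count}, $s^{5/2}\ple q|U|$, so $|U|\ple q^{3/2}$ and again $T=\PSL_2(q)$. As $v_2=2$, some point is fixed by at least $q/2-1$ conjugates of $g$. Now \eqref{count} gives $s^{5/2}\ple q\lesssim s^{3/2}$, a contradiction.
\end{proof}

\subsection{Special cases in characteristic $3$}

\begin{lemma}\label{three}
Suppose that $r=3$.
\begin{enumerate}[{\rm(i)}]
\item If $s\equiv1\pmod3$, then $U$ fixes a point.
\item If $s\equiv2\pmod3$, then $s$ is even, $T$ is generic, and $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose not. Then $U$ fixes no vertex, and since $v_3=3$, some point stabiliser $Q_0=U_x$ has index $3$ in $U$. A Cartan subgroup $H\le N_T(U)$ acts on the Frattini quotient of $U$ with all composition factors of order at least $q$. So the intersection of the $H$-conjugates of $Q_0$ has index at least $q$.

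Hence there is a chain $Q_0>Q_1>\dots>Q_m$ of normal subgroups of $U$, with $m\ge\log_3q-1$ and $Q_{j+1}=Q_j\cap Q_0^{h_j}$ for some $h_j\in H$. The point $xh_j$ is fixed by $Q_{j+1}$ but not by $Q_j$. So the $F(Q_j)$ form a strictly increasing chain of $U$-invariant weak subhexagons, with all valencies congruent to $2$ modulo $3$.

If one of them were a grid other than an ordinary hexagon, then $U$ would fix one of its vertices of valency greater than $2$. So each has an order, and $n\ge2$ from $F(Q_1)$ onwards. By (S2), $s^2\ge2^{2^{m-1}}$. This is impossible, since $s$ is at most a fixed power of $q$.

(ii) Suppose that $s$ is odd. It is not a square, so every involution fixes a full grid. Let $K_x$ be the kernel of $G_x$ on the lines through a point $x$. An element of order $3$ in $K_x$ would fix a thick proper subhexagon with $b=s$. So $K_x$ is a $3'$-group.

A Sylow $2$-subgroup of $K_x$ fixes a weak subhexagon containing all lines through $x$. It therefore fixes the $s+1$ paths from $x$ to some opposite point, and these paths lie in at most one full grid. So all involutions in this Sylow subgroup have the same grid. Hence $K_x$ is transitive on the grids of involutions of $G$ that have $x$ as a pole.

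Let $z\in T$ be an involution, and let $Y$ be the stabiliser of $F(z)$ in $G$. Counting poles shows that $|G:Y|/\Phi$ divides $|K_x|$. Thus $Y$ contains a subgroup $Q$ of index at most $3$ in a Sylow $3$-subgroup of $T$. This $Q$ normalises the pointwise stabiliser $X$ of $F(z)$ in $T$, which is a $3'$-group containing $z$.

By Jordan's theorem, $X$ has a characteristic abelian subgroup $X_0$ of bounded index. The group $Q$ permutes the boundedly many weight spaces of $X_0$ on the adjoint module. So a subgroup of bounded index in $Q$ centralises both $X_0$ and $X/X_0$, and hence centralises $X$. This is impossible, because $|T:C_T(z)|_3\ge q$.

So $s$ is even, and $T_x$ has odd index. It remains to exclude $\PSL_2(q)$, ${}^2\G_2(q)$ and $\G_2(q)$. Their proper parabolic subgroups have even index, so $T_x$ lies in none of them. Put $\rho=|T:T_x|_3\lesssim s$. For $\PSL_2(q)$, Dickson's list of subgroups gives $|T:T_x|\lesssim\rho^3$. For the other two groups, Kleidman's lists~\cite{Kleidman} give $\rho\ge|U|^{1/2}$, so $|T|\lesssim\rho^{14/3}$. Both contradict $|T:T_x|\approx s^5$.
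\end{proof}

\subsection{The remaining odd characteristics}

In this subsection $r$ divides $v$, and either $r\ge5$, or $r=3$ and $s\equiv2\pmod3$. We derive a contradiction. The group $T$ is generic, by Lemma~\ref{three}.

The $r$-part of the number of flags of $\cS$ is $\lesssim s^2$. If a nontrivial $r$-group $X$ fixes a flag, then $F(X)$ is thick, and its order $(a,b)$ satisfies $a\equiv b\equiv s\pmod r$. So any $r$-group preserving $F(X)$ has an orbit of length $\lesssim n$ on its flags. It also has an orbit of length $\lesssim\nu$ on its vertices, where $\nu=\mu$ if $r\mid s+1$, and $\nu=n$ otherwise.

By Lemma~\ref{fixer} and (S1), if $g$ has order $r$ and fixes a flag, then $F(g)$ satisfies
\begin{equation}\label{big}
n\lesssim s^{8/9},\qquad \nu^2\pi\lesssim s^{26/9}.
\end{equation}
If $r\ge5$, then moreover $n\lesssim s^{2/5}$ and $\pi\lesssim s$. By (S2), if $F(X)$ is properly contained in such an $F(g)$, then it satisfies
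\begin{equation}\label{small}
n\lesssim s^{4/9},\qquad\nu\lesssim s^{2/9},\qquad\pi\lesssim s^{11/9}.
\end{equation}

\begin{lemma}\label{nofix}
No nontrivial element of $Z$ fixes a flag.
\end{lemma}

\begin{proof}
Otherwise let $Z_1\ne1$ be maximal among the subgroups of $Z$ that fix a flag. Let $n$, $\nu$ and $\pi$ refer to $F(Z_1)$. The group $R$ acts on $F(Z_1)$, and every flag of $F(Z_1)$ has stabiliser $Z_1$ in $Z$. We distinguish three cases.

\emph{Case $k=0$.} Here $r\ge5$, and $q\lesssim n|Z_1|$. At least half of the nontrivial elements of $Z_1$ are conjugate. So \eqref{count} and Lemma~\ref{abelian} give
\[
v\ple q^2s/|Z_1|\lesssim n^2s|Z_1|\lesssim s^{24/5},
\]
a contradiction.

\emph{Case $k\ge1$ and $Z_1\ne Z$.} Put $t=|Z:Z_1|$. By Lemma~\ref{heis}, $q^kt\lesssim n$. If $F(g)\ne F(Z_1)$ for some $1\ne g\in Z_1$, then \eqref{count} and \eqref{small} give
\[
v\ple q^{2k+2}\pi\lesssim n^{4+11/4}\lesssim s^3.
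\]
Otherwise distinct conjugates of $Z_1$ in $Z$ meet trivially, by maximality. So there are $\lesssim t$ of them, and $t\ge\sqrt q$ because there are at least two. Then $q^{2k+1}t\le(q^kt)^{7/3}$, and \eqref{big} gives
\[
v\ple q^{2k+1}t\pi\lesssim n^{7/3+11/4}\lesssim s^{122/27}.
\]
Both estimates contradict $v\approx s^5$.

\emph{Case $k\ge1$ and $Z_1=Z$.} Here $v\ple|R|\pi$. Choose a vertex of $F(Z)$ whose $R$-orbit has length $\lesssim\nu$, and a neighbour $w'$ of it outside $F(Z)$. Then $|R:R_{w'}|\lesssim s\nu$.

If $F(g)=F(Z)$ for all $1\ne g\in Z$, then $Z_{w'}=1$, so $q^{k+1}\lesssim s\nu$ by Lemma~\ref{heis}. Hence $v\ple s^2\nu^2\pi\lesssim s^{44/9}$ by \eqref{big}. Otherwise \eqref{small} applies, and Lemma~\ref{heis} gives $q^k\lesssim s^{11/9}$. Hence $v\ple q^{3k}\pi\lesssim s^{44/9}$. Both are contradictions.
\end{proof}

Suppose that $k\ge1$. If $R$ is semiregular on flags, then $|R|\lesssim s^2$. Otherwise some $y\in R\setminus Z$ of order $r$ fixes a flag. The group $C_R(y)$ has order $q^{2k}$ and acts on $F(y)$. Its flag stabilisers have order at most $q^k$, by Lemmas~\ref{heis} and~\ref{nofix}. Therefore
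\begin{equation}\label{dich}
q^{2k+1}\lesssim s^2,\quad\text{or}\quad q^k\lesssim n\ \text{ for the subhexagon }F(y).
\end{equation}

\begin{lemma}\label{five}
The case $r\ge5$ does not occur.
\end{lemma}

\begin{proof}
Lemmas~\ref{free} and~\ref{nofix} give $s^3\ple q^{2k+2}$. For $k\ge1$ this contradicts both alternatives in \eqref{dich}, since $n\lesssim s^{2/5}$.

So $T=\PSL_2(q)$. Now $U$ is semiregular on flags, and $|g^G|$ divides $q^2-1$ for $g\in U$. If $r\mid s+1$, then Lemma~\ref{free}(ii) contradicts Lemma~\ref{arith}. Hence $q$ divides $\Phi_\pm$, and $q^2-1=j(s+1)\Phi_\mp$ for some positive integer $j$. It follows that $q\gtrsim s^{3/2}$ and $j\lesssim q/s$.

If $q\mid\Phi_+$, then $(s+1)\Phi_-\equiv2\pmod q$, so $q$ divides $2j+1$. If $q\mid\Phi_-$, then $(s+1)\Phi_+\equiv2(2s-1)$ and $(2s-1)^2\equiv-3\pmod q$, so $q$ divides $6j-2s+1$. Each of these numbers is odd and has absolute value less than $q$, a contradiction.
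\end{proof}

\begin{lemma}\label{last}
The case $r=3$ does not occur.
\end{lemma}

\begin{proof}
By Lemma~\ref{three}, $s$ is even and $k\ge1$. We first prove that
\begin{equation}\label{upper}
s^{27/8}\ple q^{2k+2}.
\end{equation}
Let $J\cong\SL_2(q)$ be generated by $Z$ and an opposite root subgroup, and put $C=C_T(J)$. Then $|T:C|_{3'}\approx q^{2k+2}$. Choose a quaternion subgroup $E=\langle e,e'\rangle$ of order $8$ in $J$, with $e$ and $e'$ conjugate in $J$, and put $z=e^2$.

The structure $F(E)$ is a tree or a thick subhexagon. If it is a tree, then $C$ fixes its centre. Suppose that it is thick. We claim that the inclusions
\[
F(E)\subseteq F(e)\subseteq F(z)\subseteq\cS
\]
are all strict. The last one certainly is. If $F(e)=F(z)$, then $J$ acts on $F(e)$. If $F(E)=F(e)$, then $F(e)=F(e')$ is preserved by $N_J(\langle e\rangle)$ and $N_J(\langle e'\rangle)$, which generate $J$. In either case $e$ acts trivially on $F(e)$, and hence so does its normal closure $J$. This contradicts Lemma~\ref{nofix} and proves the claim.

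By (S2), $F(E)$ has $n\le s^{1/4}$, so it has $\lesssim s^{5/8}$ vertices of one of the two types. In both cases, therefore, $C$ has an orbit $w^C$ of length $\lesssim s^{5/8}$. Since $\Phi$ divides $|w^G|$, we get
\[
\Phi\ple|T:T_w|_{3'}\le|T:C|_{3'}\,|w^C|,
\]
which is \eqref{upper}.

The first alternative in \eqref{dich} contradicts \eqref{upper}. The second gives $q^k\lesssim s^{8/9}$, so $243k\le128(k+1)$. Hence $k=1$ and $s\ple q^{32/27}$.

Choose a flag whose $R$-orbit has length $\lesssim(s+1)_3^2$, and let $D$ be its stabiliser in $R$. Then $q^3/s^2\lesssim|D|\le q$. In particular, $D\ne1$ and $(s+1)_3\gtrsim q$. Let $F(D)$ have order $(a,b)$. As $Z$ acts semiregularly on its flags, $n\gtrsim q$. Thus $n^2>s$, and $F(D)$ is a maximal proper subhexagon by (S2).

It follows that $F(g)=F(D)$ for all $1\ne g\in D$. So $|D|$ divides both $s-a$ and $s-b$. Since $(s+1)_3\gtrsim|D|$, both $a+1$ and $b+1$ are $\gtrsim|D|$. Now Lemma~\ref{fixer}(ii) gives
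\[
s^2\gtrsim\mu n^2\gtrsim q^5/s^2 .
\]
So $s\gtrsim q^{5/4}$, contrary to $s\ple q^{32/27}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

Assume Hypothesis~\ref{hyp}. By Lemma~\ref{lie}, $G$ is almost simple of Lie type, in characteristic $r$ say. If $r\nmid v$, then $r\nmid s+1$ and $U$ fixes a point. If $r\mid v$, then Lemmas~\ref{two}, \ref{five} and~\ref{last} leave only the case $r=3$ and $s\equiv1\pmod3$. There too $r\nmid s+1$, and $U$ fixes a point by Lemma~\ref{three}(i). So Lemma~\ref{parabolic} applies in every case, and Theorem~\ref{main} follows.

A Moore graph of girth $12$ and valency $s+1$ is the incidence graph of a generalised hexagon of order $(s,s)$ \cite[\S6.9]{BCN}. It is vertex-transitive exactly when the hexagon is point-transitive and self-dual. Since $\mathsf H(s)$ is self-dual if and only if $s$ is a power of $3$ \cite[\S3.5]{VM}, Corollary~\ref{cor} follows from Theorem~\ref{main}. \qed

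\end{document}
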